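\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\theoremstyle{plain}
\newtheorem{themain}{Theorem}
\renewcommand{\thethemain}{\Alph{themain}}
\newtheorem*{classical}{Classical cases}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\h}{\mathbb H^3}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\I}{\mathrm I}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\III}{\mathrm{I\!I\!I}}
\newcommand{\BK}{\mathsf K}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
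\title[Complete CGC surfaces in $\mathbb H^3$]{Complete constant Gaussian curvature surfaces in the hyperbolic three-space and surjective harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C42, 58E20, Secondary 30F30, 53C43}
\keywords{Constant Gaussian curvature; completeness; harmonic diffeomorphisms; asymptotic Plateau problem}

\begin{abstract}
We classify the complete surfaces of constant Gaussian curvature $-1<K<0$ in the hyperbolic three-space, with no assumption on topology or properness. We first give a necessary and sufficient condition for completeness in terms of the vertical trajectories of the Klotz differential. We then give one in terms of the hyperbolic Gauss map, which decides when the solution of the asymptotic Plateau problem is complete. As a consequence, we determine exactly which holomorphic quadratic differentials on the disk or the plane are Hopf differentials of harmonic diffeomorphisms onto the hyperbolic plane.
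\end{abstract}
\maketitle

\section*{Introduction}
The complete surfaces of constant Gaussian curvature $K$ in the hyperbolic three-space $\h$ have long been understood for all $K$ outside one interval; see \cite{Spivak,Nomizu}.
\begin{classical}\mbox{}
\begin{enumerate}
\item For $K<-1$ there are none, and for $K=-1$ they are ruled.
\item For $K\ge0$ they are spheres, horospheres and tubes around geodesics.
\end{enumerate}
\end{classical}

For $-1<K<0$ there are many, by the work of Rosenberg and Spruck \cite{RS}. In this range the existing classifications concern the larger class of \emph{weakly complete} surfaces, for which the sum $\I+\III$ of the first and third fundamental forms is complete. Inoguchi and Kobayashi \cite{IK} parametrized the simply connected ones by their \emph{Klotz differential} $Q\,\dd z^2$, the $(2,0)$-part of $\I$ in the conformal structure of $\II$. Labourie \cite{La} and Smith \cite{Smith} parametrized those of any topology by their hyperbolic Gauss map. Neither parametrization tells which surfaces are complete, and many are not.

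The same question is a basic one about harmonic maps. Wan and Au \cite{Wan,WanAu} attached to a holomorphic quadratic differential on the unit disk $\D$ or on $\C$ a harmonic diffeomorphism \emph{into} $\mathbb H^2$. This map is \emph{onto} exactly when the corresponding surface is complete. It is onto for bounded differentials on $\D$ \cite{Wan}. It is not onto for polynomials \cite{HTTW}, nor for several classes of transcendental entire functions \cite{ATW}. Schoen and Yau conjectured that it is never onto when the domain is $\C$, and Collin and Rosenberg \cite{CR} disproved this by a construction of minimal graphs. For the related spacelike surfaces in Minkowski three-space, Bonsante, Seppi and Smillie \cite{BSS} found sufficient conditions for completeness, and others for incompleteness, in terms of a support function at infinity. To our knowledge no necessary and sufficient condition on the differential has been given.

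Our first aim is to give one. Let $q$ be a holomorphic quadratic differential. Near a point $p$ with $q(p)\ne0$ we can write $q=\dd w^2$, where $w=x+iy$ and $w(p)=0$. Let $R(p)$ be the largest $L$ such that this parametrization extends to the square $|x|+|y|<L$. A \emph{vertical ray} is a trajectory $x=\mathrm{const}$ which is defined for all $0\le y<\infty$.

\begin{themain}\label{thm:A}
Let $f:M\to\h$ be a weakly complete surface of constant Gaussian curvature $-1<K<0$ with Klotz differential $Q\,\dd z^2$, and set $q=-4KQ\,\dd z^2$. The following are equivalent.
\begin{enumerate}
\item The surface $f$ is complete.
\item Every vertical ray of $q$ has infinite length in the induced metric.
\item Every vertical ray $\tau$ of $q$ satisfies
\begin{equation}\label{eq:crit}\tag{$*$}
\int_0^\infty e^{-R(\tau(y))}\,\dd y=\infty .
\end{equation}
\end{enumerate}
\end{themain}
Condition \eqref{eq:crit} involves only the flat geometry of $q$, and not the solution of the Gauss equation. Theorem \ref{thm:A} is proved in Section \ref{sbsc:A}.

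Our second aim is to read completeness from the hyperbolic Gauss map $G:M\to\hat\C=\partial_\infty\h$. We lift $G$ to the universal cover $\widetilde M$. An \emph{exponential chart} is an injective continuous map $k$ from a domain of the $(s+it)$-plane into $\widetilde M$ such that $G\circ k=A\circ\exp$ for a M\"obius transformation $A$. Let $W(p)$ be the supremum of those $L$ for which there is an exponential chart on $|s|+|t|<L$ with $k(0)=p$. A \emph{spiral} is an exponential chart on the half-strip $\{|s|<1,\ t>-1\}$.

\begin{themain}\label{thm:B}
A weakly complete surface of constant Gaussian curvature $-1<K<0$ is complete if and only if every spiral $k$ of its hyperbolic Gauss map satisfies
\begin{equation}\label{eq:crit2}\tag{$**$}
\int_0^\infty e^{-\sqrt{-K}\,W(k(it))}\,\dd t=\infty .
\end{equation}
\end{themain}
This is proved in Section \ref{sbsc:B}.

Our last and main aim is the classification. Let $\mathcal{QD}_*$ be the set of isomorphism classes of pairs $(X,q)$ such that $X=\D$ or $\C$, the holomorphic quadratic differential $q$ is nonconstant if $X=\C$, and every vertical ray satisfies \eqref{eq:crit}. Surfaces and maps are identified when they differ by a reparametrization.

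\begin{themain}\label{thm:C}
Fix $-1<K<0$.
\begin{enumerate}
\item The map $f\mapsto-4KQ\,\dd z^2$ is a bijection from the simply connected complete surfaces of constant Gaussian curvature $K$ in $\h$, up to orientation-preserving isometries of $\h$, onto $\mathcal{QD}_*$.
\item The map $f\mapsto G$ is a bijection from the complete surfaces of constant Gaussian curvature $K$ in $\h$, of arbitrary topology, onto the local homeomorphisms $G:M\to\hat\C$ all of whose spirals satisfy \eqref{eq:crit2}, other than the homeomorphisms onto $\hat\C$ or onto the complement of a point.
\item A holomorphic quadratic differential $\Phi$ on $X=\D$ or $\C$ is the Hopf differential of a harmonic diffeomorphism of $X$ onto $\mathbb H^2$ if and only if $(X,4\Phi)\in\mathcal{QD}_*$.
\end{enumerate}
\end{themain}
The proof, in Section \ref{sbsc:C}, combines Theorems \ref{thm:A} and \ref{thm:B} with the two known existence theorems recalled in Section \ref{sbsc:exist}. We draw four consequences. The boundedness condition of \cite{Wan,IK} can be relaxed to a $\log\log$ growth condition, whose sharp constant is $2/\pi$ (Corollary \ref{cor:growth}). A generic entire function is the Hopf differential of a counterexample to the Schoen--Yau conjecture (Corollary \ref{cor:generic}). A surface is complete as soon as its Gauss map takes three values only finitely often (Corollary \ref{cor:picard}). Finally, each asymptotic Plateau problem has a critical curvature which separates its complete solutions from its incomplete ones, and every value in $(-1,0)$ occurs (Corollary \ref{cor:critical}).

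Section \ref{sc:pre} collects the structure equations and basic estimates. Section \ref{sc:Klotz} treats the Klotz differential, and Section \ref{sc:Gauss} the Gauss map. Section \ref{sc:class} contains the classification and its consequences. An appendix lists the facts on the equation $\Delta v=v$ that we use.

\section{Preliminaries}\label{sc:pre}
In this section we write the structure equations in the flat coordinates of the Klotz differential and estimate their solution. Surfaces are smooth and connected. We put
\[
\kappa=\sqrt{-K},\qquad \sigma=\sqrt{1+K}.
\]
In Sections \ref{sc:pre}--\ref{sc:Gauss}, the letters $C$ and $c$ denote positive constants which depend only on $K$ and on any indicated parameters.

\subsection{Structure equations}
Let $f:M\to\h\subset\mathbb E^{1,3}$ have constant Gaussian curvature $-1<K<0$. Choose the unit normal $n$ so that $\dd n=\dd f\circ B$ with $B$ positive definite; then $\det B=\sigma^2$. The \emph{hyperbolic Gauss map} $G=[f+n]$ is a local diffeomorphism into $\hat\C$. We orient $M$ so that $G$ preserves orientation.

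Give $M$ the conformal structure of $\II=\langle\dd f,\dd n\rangle$. By \cite[Sections 1 and 2]{IK},
\[
\I=Q\,\dd z^2+(e^u+|Q|^2e^{-u})|\dd z|^2+\bar Q\,\dd\bar z^2,\qquad
\II=\sigma(e^u-|Q|^2e^{-u})|\dd z|^2,
\]
where $Q$ is holomorphic, $e^u>|Q|$ and $u_{z\bar z}=\frac{\kappa^2}2(e^u-|Q|^2e^{-u})$. Set
\[
q=4\kappa^2Q\,\dd z^2,\qquad h=4\kappa^2e^u|\dd z|^2,\qquad e^{-2\omega}=|q|/h,\qquad g=\kappa^2\,\I .
\]
Thus $0<\omega\le\infty$. Where $q=\dd w^2$ with $w=x+iy$, we obtain
\begin{equation}\label{eq:g}
g=\cosh^2\omega\,\dd x^2+\sinh^2\omega\,\dd y^2,\qquad \Delta\omega=\sinh\omega\cosh\omega .
\end{equation}
Since $\tanh$ is concave on $(0,\infty)$, the second equation gives two linear inequalities:
\begin{equation}\label{eq:subsuper}
\Delta\omega\ge\omega,\qquad \Delta\tanh\omega\le\tanh\omega .
\end{equation}
The principal frame $e_1,e_2$ satisfies $\langle\dd e_1,e_2\rangle=\omega_x\,\dd y-\omega_y\,\dd x$ and
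\begin{equation}\label{eq:frame}
\kappa\,\dd f=\cosh\omega\,\dd x\,e_1+\sinh\omega\,\dd y\,e_2,\qquad
\kappa\,\dd n=\sigma(\sinh\omega\,\dd x\,e_1+\cosh\omega\,\dd y\,e_2).
\end{equation}
Hence $f$ is weakly complete if and only if $h$ is complete. The curvature of $h$ is $K_h=-\frac14(1-e^{-4\omega})$.

We also use the metric $\rho=\langle\dd f+\dd n,\dd f+\dd n\rangle$. At a point $p$ it is the pullback by $G$ of the visual metric of $f(p)$. Its curvature is $K_\rho=K/\det(1+B)$. From \eqref{eq:frame},
\begin{equation}\label{eq:compare}
\tfrac14(1-e^{-2\omega})^2h\le g\le h,\qquad \sigma^2h\le\kappa^2\rho\le h,\qquad K_\rho\le-\tfrac{\kappa^2}4\tanh2\omega .
\end{equation}

\subsection{Two existence theorems}\label{sbsc:exist}
The following results are used only in Section \ref{sc:class}.

\begin{theorem}[\cite{Wan,WanAu}; see also \cite{Li,IK}]\label{thm:Wan}
Let $q$ be a holomorphic quadratic differential on $X=\D$ or $\C$. Unless $X=\C$ and $q$ is constant, there is exactly one complete conformal metric $h>|q|$ of curvature $-\frac14(1-|q|^2/h^2)$. In the excluded case there is none.
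\end{theorem}

\begin{theorem}[\cite{Smith}, completing \cite{La}]\label{thm:Smith}
Let $G:M\to\hat\C$ be a local homeomorphism. Assume that its lift to $\widetilde M$ is not, up to reparametrization and M\"obius transformations, the identity of $\hat\C$, the inclusion of $\C$, or $\exp:\C\to\hat\C$. Then for each $-1<K<0$ there is exactly one weakly complete surface $f:M\to\h$ of constant Gaussian curvature $K$ with hyperbolic Gauss map $G$.
\end{theorem}

\subsection{Natural charts and basic estimates}
Until the end of Section \ref{sc:Gauss} we assume that $h$ is complete. We also assume that $M$ is simply connected, since Theorems \ref{thm:A} and \ref{thm:B} are unchanged on passing to the universal cover.

\begin{definition}
A \emph{natural chart} at $p$ is a holomorphic map $j$ from a domain $U\ni0$ of $\C$ into $M$ with $j(0)=p$ and $j^*q=\dd w^2$. When $U$ is a disk centered at $0$ we call it a \emph{flat disk}. For $0<\mu\le1$, let $R_\mu(p)$ be the supremum of those $L$ for which a natural chart at $p$ exists on $|x|+\mu|y|<L$. At the zeros of $q$ we put $R_\mu=0$.
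\end{definition}
Thus $R_\mu\le R_1=R$, and $R_\mu$ is $1$-Lipschitz for the norm $|\dd x|+\mu|\dd y|$. A natural chart on a convex domain is injective, because $|q|$ has no geodesic loops on a simply connected surface \cite[\S14]{Strebel}. A bounded straight segment on which $\omega$ is bounded has finite $h$-length, so it ends at a point of $M$ where $q\neq0$. In other words, \emph{natural charts continue as long as $\omega$ stays bounded}.

Estimates of the following kind are well known; compare \cite{Minsky,HTTW,AMM}.

\begin{lemma}\label{lm:basic}\mbox{}
\begin{enumerate}
\item The function $e^{-2\omega}$ is $C$-Lipschitz for $h$.
\item For each $a>0$ we have $|\nabla\omega|\le C_a\,\omega$ on $\{\omega\le a\}$, in natural charts. Hence, given $r$, a point $p$ with $\omega(p)$ small enough is the center of a flat disk of radius $r$ on which $\omega\le e^{Cr}\omega(p)$.
\item At the center of a flat disk of radius $r\ge1$ we have $\omega\le4$ and $\omega\le Ce^{-r/2}$.
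\end{enumerate}
\end{lemma}
\begin{proof}
(1) On the unit $h$-ball about $p$, solve $\Delta_h\varphi=K_h$ with zero boundary values. Since $-\frac14\le K_h\le0$, comparison with the squared distance from $p$ gives $0\le\varphi\le\frac1{16}$. The metric $e^{2\varphi}h$ is flat, and its exponential map at $p$ is a conformal parametrization by $|z|<1$ with $h=e^{-2\varphi}|\dd z|^2$. Both $\varphi$ and $\Delta\varphi$ are bounded, so $\nabla\varphi(0)$ is bounded. Moreover $q=P(z)\,\dd z^2$ with $|P|\le1$, so $|P'(0)|\le1$. The claim follows from $e^{-2\omega}=|P|e^{2\varphi}$.

(2) By (1), a point with $\omega\le a$ is the center of a flat disk of radius $c_a$ on which $\omega\le a+1$. There $\omega$ is a positive solution of $\Delta\omega=V\omega$ with $V$ bounded. Apply the Harnack inequality and the interior gradient estimate.

(3) We have $\Delta\omega\ge\frac23\omega^3$, and $4/(1-|w|^2)$ satisfies the opposite inequality on the unit disk. So $\omega\le4$ at the center of every flat unit disk. By \eqref{eq:subsuper} it follows that $\omega\le4\mathsf I_0(|w|)/\mathsf I_0(r-1)$ on $|w|\le r-1$; see Appendix \ref{ap:Bessel}.
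\end{proof}
In particular $R$ is finite, since $\omega>0$.

\section{Completeness and the Klotz differential}\label{sc:Klotz}
In this section we show that $\int\omega\,\dd y$ and $\int e^{-R}\,\dd y$ converge on the same vertical rays. The pointwise bounds of Lemma \ref{lm:basic} lose too much for this. We instead superpose barriers placed at the obstacles to extending the natural chart, and integrate each of them exactly along the ray.

\subsection{An upper bound for the length}
\begin{proposition}\label{prop:upper}
Let $\tau:[0,Y]\to M$ be a vertical segment on which $R(y):=R(\tau(y))\ge4$. Then
\[
\int_0^Y\omega(\tau(y))\,\dd y\le C\Big(\int_0^Ye^{-R(y)}\,\dd y+e^{-R(0)/2}+e^{-R(Y)/2}\Big).
\]
\end{proposition}
\begin{proof}
The natural chart with $j(iy)=\tau(y)$ extends to the union of the squares of size $R(y)$ centered at the points $iy$. Let
\[
U=\bigcup_{0\le y\le Y}\{x+iy'\mid |x|+|y'-y|<R(y)-2\}.
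\]
Then $\omega\le4$ on $\overline U$ by Lemma \ref{lm:basic}(3). Let $\mathcal P$ be a maximal $1$-separated subset of $\partial U$. The inequality
\[
\omega(w)\le\frac4{\BK_0(1)}\sum_{b\in\mathcal P}\BK_0(|w-b|)
\]
holds on $\partial U$, and hence on $U$ by \eqref{eq:subsuper}. We integrate it over $i[0,Y]$.

A point $b$ with $0\le\Im b\le Y$ has $|\Re b|\ge R(\Im b)-2$. By \eqref{eq:intK} its term has integral at most $\pi e^{-|\Re b|}$. Since $\mathcal P$ is $1$-separated and $R$ is $1$-Lipschitz, these points together contribute at most
\[
C\sum_{n\in\mathbb Z\cap[0,Y]}e^{-R(n)}\le Ce^{-R(0)}+C\int_0^Ye^{-R(y)}\,\dd y .
\]
A point with $\Im b<0$ has $|b|\ge(R(0)-2)/\sqrt2$, and $|iy-b|^2\ge|b|^2+y^2$ for $y\ge0$. Its term has integral at most $\pi e^{-|b|}$, so these points contribute at most $Ce^{-R(0)/2}$. The points with $\Im b>Y$ are treated in the same way.
\end{proof}

\subsection{A lower bound for the length}
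\begin{proposition}\label{prop:lower}
If $\int_0^\infty\omega(\tau(y))\,\dd y<\infty$ on a vertical ray $\tau$, then $\int_0^\infty e^{-R_\mu(\tau(y))}\,\dd y<\infty$ for every $0<\mu\le1$.
\end{proposition}
\begin{proof}
\emph{Step 1: the obstacles.} For an integer $n\ge0$, let $b_n\le\infty$ be the supremum of those $b$ for which the natural chart $j(iy)=\tau(y)$ extends to $[-b,b]\times[n,n+1]$ with $\omega<1$. By Lemma \ref{lm:basic}(2), $\omega\to0$ along $\tau$ and $b_n\to\infty$. After discarding an initial part of $\tau$, we may assume that all $b_n$ exceed a large absolute constant. The chart is defined on the interior $S$ of $\bigcup_{n\ge0}(-b_n,b_n)\times[n,n+1]$. If $b_n<\infty$, it extends to the closed $n$-th rectangle, and $\omega=1$ at some point $\pm b_n+iy_n$ with $n\le y_n\le n+1$.

Put $b_{-1}=0$. Then $R_\mu(\tau(y))\ge\min_{n\ge-1}(b_n+\mu|y-n|)-1$. So it suffices to show that $\sum e^{-b_n}<\infty$.

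Call $m\ge-1$ \emph{extremal} if $b_m\le b_n+|n-m|$ for all $n\ge-1$. For given $n$, an index $m$ minimizing $b_m+|n-m|$ is extremal, and it satisfies $b_n\ge b_m+|n-m|$. Therefore
\begin{equation}\label{eq:extremal}
\sum_ne^{-b_n}\le3\sum_{m\ \mathrm{extremal}}e^{-b_m}.
\end{equation}

\emph{Step 2: a barrier for each extremal obstacle.} Let $m\ge0$ be extremal, so that $b_m\le m+1$. Suppose that $\omega(b_m+iy_m)=1$; the other sign is symmetric. Put
\[
a=b_m-4,\qquad p_m=a+iy_m,\qquad \xi=a-x,\qquad \eta=y-y_m .
\]
Let $T_m$ be the triangle $\{|\eta|\le\xi\le a+1\}$, and let $D_m$ be the closed unit disk about its apex $p_m$. A point of $T_m$ has $x\ge-1$ and $y\ge2$. If it has $n\le y\le n+1$, then $|n-m|\le\xi+1$, and extremality gives $b_n\ge x+3$. Hence $T_m\subset S$. Similarly $D_m\subset S$. Joining $D_m$ to $b_m+iy_m$ by a horizontal segment and using Lemma \ref{lm:basic}(2), we get
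\begin{equation}\label{eq:apex}
\tanh\omega\ge c\quad\text{on }D_m .
\end{equation}

Let $v(\xi,\eta)$ be the solution \eqref{eq:v} of $\Delta v=v$. It is positive for $|\eta|<\xi$ and zero for $|\eta|=\xi>0$. Define
\[
v_m=\max\{0,\ v(\xi,\eta)-v(2a+2-\xi,\eta)\}\quad\text{on }T_m\setminus\{p_m\},
\]
and $v_m=0$ outside $T_m$. The difference inside the braces is nonpositive on $\partial T_m\setminus\{p_m\}$. So $v_m$ is continuous and satisfies $\Delta v_m\ge v_m$ weakly on $\C\setminus\{p_m\}$, and $0\le v_m\le\BK_2(|w-p_m|)$. The ray $\tau$ lies on the line $\xi=a$. By \eqref{eq:v} and because $a$ is large,
\begin{equation}\label{eq:flux}
\int_0^\infty v_m(iy)\,\dd y\ge\int_{-a}^a\big(v(a,\eta)-v(a+2,\eta)\big)\,\dd\eta
=\pi(1-e^{-2})e^{-a}+O(e^{-\sqrt2a})\ge e^{-a}.
\end{equation}

\emph{Step 3: superposition.} Let $V$ be the sum of $v_m$ over a finite set $\mathcal N$ of extremal indices $m\ge0$. Its support is compact in $S$. Since $m\le\Im p_m\le m+1$ and $\BK_2$ decays exponentially, we have $V\le C$ outside the interiors of the disks $D_m$, $m\in\mathcal N$, with $C$ independent of $\mathcal N$. By \eqref{eq:apex}, $V\le C'\tanh\omega$ on the boundary of the union of these disks. By \eqref{eq:subsuper} and the maximum principle, the same inequality holds on the rest of $S$ outside the disks, and in particular on $\tau$. Now \eqref{eq:flux} gives
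\[
\sum_{m\in\mathcal N}e^{-b_m}\le C\int_0^\infty\omega(\tau(y))\,\dd y .
\]
Together with \eqref{eq:extremal}, this proves the proposition.
\end{proof}

\subsection{The first completeness criterion}\label{sbsc:A}
\begin{proof}[Proof of {\rm Theorem \ref{thm:A}}]
If $q\equiv0$, then $g=h/4$ is complete and there are no vertical rays. Assume $q\not\equiv0$. By \eqref{eq:g}, the $g$-length of a vertical ray is $\int\sinh\omega\,\dd y$.

$(2)\Leftrightarrow(3)$: On a ray of finite length, \eqref{eq:crit} fails by Proposition \ref{prop:lower}. Conversely, if \eqref{eq:crit} fails on a ray, then $R\to\infty$ along it, since $R$ is Lipschitz. So $\omega\to0$ along the ray, and the ray has finite length by Proposition \ref{prop:upper}.

$(1)\Rightarrow(2)$: If $g$ is complete, a ray of finite length stays in a compact set. There $\omega$ has a positive lower bound, so the length is infinite, a contradiction.

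$(2)\Rightarrow(1)$: Suppose that $\gamma$ is a divergent path of finite $g$-length. Since $h$ is complete, we can parametrize $\gamma$ on $[0,\infty)$ by $h$-arclength. By \eqref{eq:compare} and Lemma \ref{lm:basic}(1), the function $1-e^{-2\omega}$ is integrable and Lipschitz along $\gamma$. Hence $\omega(\gamma(t))\to0$.

Discard an initial part of $\gamma$, and continue $w=x+iy$ along the rest, starting from $w=0$. By Lemma \ref{lm:basic}(2) and \eqref{eq:g}, we may assume that each $\gamma(t)$ is the center of a flat disk of radius $3$ on which $\omega\le C\omega(\gamma(t))$, and that
\[
\int_\gamma|\dd x|\le1,\qquad\int_\gamma\omega\,|\dd y|<\infty .
\]
The point with coordinate $iy(t)$ in this disk moves along the vertical trajectory $\tau$ through $\gamma(0)$. Thus $\tau$ is defined on $[y(t)-1,y(t)+1]$, and $\omega(\tau(y(t)))\le C\omega(\gamma(t))\to0$. In particular $y(t)$ is unbounded, say from above. Then $\tau|_{[0,\infty)}$ is a vertical ray with
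\[
\int_0^\infty\sinh\omega(\tau(y))\,\dd y\le C\int_\gamma\omega\,|\dd y|<\infty,
\]
which contradicts (2).
\end{proof}

\section{Completeness and the hyperbolic Gauss map}\label{sc:Gauss}
In this section we show that natural charts and exponential charts have the same size up to an additive constant. An additive error is needed, since these sizes appear in exponents. Theorem \ref{thm:B} then follows from the results of Section \ref{sc:Klotz}. We use the notation
\[
\zeta=\frac{x+i\sigma y}{\kappa},\qquad \Diamond_L=\{s+it\mid |s|+|t|<L\}.
\]
Thus a natural chart at $p$ exists for $\zeta\in\Diamond_L$ exactly when $\kappa L\le R_\sigma(p)$.

\subsection{From natural charts to exponential charts}
In the upper half-space model, take as reference the frame at the point of height one over $0$ whose vectors $e_1,e_2,n$ point to $\infty,i,1\in\hat\C$. Let $\Psi$ be an $\mathrm{SL}_2\C$-valued map which carries it to $(f,e_1,e_2,n)$. Then $G=\Psi\cdot1$, where the dot denotes the M\"obius action. For $\omega=0$, the equations \eqref{eq:frame} describe the screw motions with translation $x/\kappa$ and angle $\sigma y/\kappa$. By Lemma \ref{lm:basic}(2) it follows that
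\begin{equation}\label{eq:Lax}
\Psi^{-1}\dd\Psi=\Lambda\,\dd\zeta+E,\qquad\Lambda=\tfrac12\diag(1,-1),\qquad |E|\le C\omega\ \text{ where }\omega\le4 .
\end{equation}
We compare $\Psi$ with the model $e^{\zeta\Lambda}$, as Dumas and Wolf \cite{DW} do for affine spheres.

\begin{lemma}\label{lm:frame}\mbox{}
\begin{enumerate}
\item Suppose that a natural chart exists for $\zeta\in\Diamond_L$, and let $C\le\ell<L$. Then on $\Diamond_{L-\ell}$ we have $G=A(e^Z)$, where $A$ is a M\"obius transformation and $\|Z-\zeta\|_{C^1}\le Ce^{-c\ell}$.
\item For each $r>0$ there is $\varepsilon(r)>0$ with the following property. Let $\zeta\in i[0,T]$ be a vertical segment, or a ray if $T=\infty$, such that $\omega(0)\le\varepsilon(r)$ and $\int_0^T\omega(it)\,\dd t\le\varepsilon(r)$. Then the natural chart extends to its $r$-neighborhood in the $\zeta$-plane, and there $G=\Psi(0)\cdot e^Z$ with $Z(0)=0$ and $\|Z-\zeta\|_{C^1}\le\frac1{10}$.
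\end{enumerate}
\end{lemma}
\begin{proof}
For a constant matrix $A_0$ put $N=e^{-\zeta\Lambda}A_0\Psi$. By \eqref{eq:Lax}, its rows satisfy
\[
\dd N_1=N_1\big(\diag(0,-1)\,\dd\zeta+E\big),\qquad
\dd N_2=N_2\big(\diag(1,0)\,\dd\zeta+E\big).
\]
By choosing the rows of $A_0$, we may prescribe each row of $N$ at any one point. Along a path on which $\Re\zeta$ is nondecreasing, the first equation with $E=0$ does not increase norms and has the constant solution $(1,0)$. So if $N_1=(1,0)$ at the start of such a path, Gronwall's inequality gives
\[
|N_1-(1,0)|\le\exp\Big(\int|E|\Big)-1 .
\]
The same holds for $N_2$ and $(0,1)$ when $\Re\zeta$ is nonincreasing. If $N$ is close to the identity, then $A_0$ is invertible and $G=A_0^{-1}\cdot e^Z$ with $Z=\zeta+\log(N\cdot1)$. In that case the equations also give $|\dd N|\le C(|N-\mathrm{id}|+|E|)$.

(1) Prescribe $N_1=(1,0)$ at the left vertex of $\Diamond_{L-\ell}$, and $N_2=(0,1)$ at the right vertex. From either vertex, reach a given point by moving first along the real axis and then vertically. Lemma \ref{lm:basic}(3) gives $|E|\le Ce^{-c(L-|s|-|t|)}$ at $\zeta=s+it$. Hence $\int|E|\le Ce^{-c\ell}$ on these paths.

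(2) Write $\varepsilon=\varepsilon(r)$. By Lemma \ref{lm:basic}(2), we have $\omega\le C\varepsilon$ on the segment, and the chart extends to the $r$-neighborhood with $\omega\le C_r\varepsilon$. Take $N(0)=\mathrm{id}$. Then $|N-\mathrm{id}|\le C\varepsilon$ on the segment, and so $|N-\mathrm{id}|\le C_r\varepsilon$ on its neighborhood.
\end{proof}

On a convex domain, a map $Z$ with $\|Z-\zeta\|_{C^1}\le\frac1{10}$ is injective. Its image contains every point of the domain at distance at least $1$ from the boundary. Composing $Z^{-1}$ with the natural chart therefore gives an exponential chart.

\subsection{From exponential charts to natural charts}
\begin{lemma}\label{lm:phi}
Let $k$ be an exponential chart with variable $Z$, and write $k^*\rho=e^{2\phi}|\dd Z|^2$.
\begin{enumerate}
\item If $k$ is defined on $|Z-Z_0|<1$, then $\phi(Z_0)\le C$.
\item If $k$ is defined on $|Z-Z_0|<10$, then $\phi(Z_0)\ge-C$.
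\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $Z_0=0$ and $G\circ k=\exp$.

(1) We use the usual comparison with equidistant surfaces \cite{RS,La}. Let $D\subset\hat\C$ be a round disk with Poincar\'e metric $\rho_D$, and suppose that $G^{-1}$ has a branch on $\overline D$. We claim that on the lifted disk
\begin{equation}\label{eq:disk}
\rho\le\frac{1+\sigma}{1-\sigma}\,G^*\rho_D .
\end{equation}
Let $\nu$ be the unit spacelike vector such that $D$ consists of the future null directions whose product with $\nu$ is positive. Put $F=\langle f+n,\nu\rangle$. Then $\rho=F^2G^*\rho_D$, and $F$ vanishes on the boundary of the lifted disk. At a maximum point of $F$, the vector $\nu$ is orthogonal to $\dd f$. So there $\langle f,\nu\rangle=\sinh d$, $\langle n,\nu\rangle=\cosh d$ and $F=e^d$ for some $d$. The Hessian of $F$ at this point is $(1+B)(\sinh d-B\cosh d)\le0$. Hence both principal curvatures are at least $\tanh d$, and so $\tanh d\le\sigma$. This proves \eqref{eq:disk}. Apply it to the disk of radius $\frac12$ about $1$.

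(2) On the unit $h$-ball about $p=k(0)$, the map $f$ stays within $1/\kappa$ of $f(p)$. By \eqref{eq:compare}, the pullback by $G$ of the visual metric of $f(p)$ is at least $c\,h$ on this ball. Since $h$ is complete, $G^{-1}$ has a branch through $p$ on a disk $D$ of fixed visual radius about $G(p)=1$. Thus $G^*\rho_D\le C\rho$ at $p$.

If $\phi(0)$ were very negative, then $\hat\C\setminus D$ would have very small spherical diameter. A small detour of the unit circle would give a loop $e^{\beta}$ in $D$, where $\beta$ is a path from $0$ to $2\pi i$ in $|Z|<10$. The lift of this loop from $p$ is closed, and it equals $k\circ\beta$. This contradicts the injectivity of $k$.
\end{proof}

\begin{proposition}\label{prop:RW}
We have $|R_\sigma-\kappa W|\le C$ on $M$.
\end{proposition}
\begin{proof}
The inequality $\kappa W\ge R_\sigma-C$ follows from Lemma \ref{lm:frame}(1) with $\ell$ a large constant, after translating $Z$ so that it vanishes at the center.

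For the converse, let $k$ be an exponential chart on $\Diamond_L$ with $G\circ k=A\circ\exp$ and $L$ large. We identify $\Diamond_L$ with its image. By Lemma \ref{lm:phi} and \eqref{eq:compare}, on $\Diamond_{L-15}$ we have
\[
|\phi|\le C,\qquad c\,|\dd Z|^2\le h\le C|\dd Z|^2,\qquad \Delta\phi=-K_\rho e^{2\phi}\ge c\tanh2\omega .
\]
Suppose that $\omega(Z_0)\ge1$ at a point $Z_0\in\Diamond_{L-20}$. Then $\omega\ge\frac12$ on a disk of radius $c$ about $Z_0$, by Lemma \ref{lm:basic}(1). So the mean of the subharmonic function $\phi$ over a circle $|Z-Z_0|=r\ge1$ in $\Diamond_{L-15}$ is at least $c\log r-C$. Since $\phi$ is bounded, $Z_0$ lies within a bounded distance of $\partial\Diamond_L$.

Therefore $\omega<1$ on $\Diamond_{L'}$, where $L'=L-C$. On this square $q$ has no zeros, and $|q|$ is comparable with $|\dd Z|^2$. So $\zeta$ is a function of $Z$ there, which we normalize by $\zeta(0)=0$. It is determined up to sign.

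Let $Z_0\in\Diamond_{L'}$ be at a large distance $d$ from the boundary. The natural chart at $Z_0$ exists on a square $\Diamond_{2cd}$ and takes values in $\Diamond_{L'}$. Lemma \ref{lm:frame}(1) with $\ell=cd$ gives $G=A'(e^{Z'})$, where $Z'$ is exponentially close in $C^1$ to $\zeta-\zeta(Z_0)$. Thus $e^Z=A^{-1}A'(e^{Z'})$. Since $Z$ is finite, the zero $\alpha_0$ and the pole $\alpha_\infty$ of $A^{-1}A'$ lie outside the annulus $\{|\log|z||<cd-6\}$, which is covered by $e^{Z'}$. In the formula
\begin{equation}\label{eq:twocharts}
\frac{\dd Z}{\dd Z'}=\frac{e^{Z'}}{e^{Z'}-\alpha_0}-\frac{e^{Z'}}{e^{Z'}-\alpha_\infty},
\end{equation}
each fraction is therefore within $Ce^{-cd}$ of $0$ or of $1$ at $Z_0$. The left side is bounded away from zero, because the metrics are comparable. It follows that $\dd\zeta=\pm\dd Z+O(e^{-cd})$ at $Z_0$, with a smaller $c$.

By continuity the sign does not depend on $Z_0$, and we take it to be $+$. Integrating first along the real axis and then vertically gives $\|\zeta-Z\|_{C^1}\le\frac1{10}$ on $\Diamond_{L-C}$, for a larger $C$. Inverting $\zeta$, we obtain $R_\sigma(k(0))\ge\kappa L-C$.
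\end{proof}

\subsection{The second completeness criterion}\label{sbsc:B}
\begin{proof}[Proof of {\rm Theorem \ref{thm:B}}]
In this proof we parametrize vertical trajectories by $t=\Im\zeta=\sigma y/\kappa$.

Suppose that $f$ is not complete. By Theorem \ref{thm:A} there is a vertical ray $\tau$ with $\int\omega\,\dd t<\infty$. After discarding an initial part of $\tau$, we can apply Lemma \ref{lm:frame}(2) with $r=3$. This yields a spiral $k$ such that $k(it)$ is at bounded flat distance from $\tau(t)$. By Proposition \ref{prop:lower} with $\mu=\sigma$ and Proposition \ref{prop:RW}, the integral in \eqref{eq:crit2} converges.

Conversely, suppose that the integral converges for a spiral $k$. We may assume that $G\circ k=\exp$. Put $\gamma(t)=k(it)$. By Lemma \ref{lm:phi}(1), $\gamma$ has bounded $h$-speed, so $R_\sigma\circ\gamma$ is Lipschitz. Proposition \ref{prop:RW} and Lemma \ref{lm:basic}(3) then give
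\begin{equation}\label{eq:alonggamma}
\int_0^\infty e^{-R_\sigma(\gamma(t))}\,\dd t<\infty,\qquad R_\sigma(\gamma(t))\to\infty,\qquad\omega(\gamma(t))\to0 .
\end{equation}
We show that a vertical ray follows $\gamma$ at bounded distance.

Let $C_1$ be a bound for the $\zeta$-length of $\gamma$ on intervals of length $2\pi$. Put $r=C_1+10$ and $\varepsilon=\varepsilon(r)$. Choose $t_0$ large, and center $\zeta$ at $\gamma(t_0)$. By Lemma \ref{lm:frame}(2) with $T=0$, the function $\beta(t)=Z(\gamma(t_0+t))$ is defined for $0\le t\le2\pi$. It satisfies $\beta(0)=0$, $|\beta|\le C_1+1$ and
\begin{equation}\label{eq:beta}
\Psi(0)\cdot e^{\beta(t)}=e^{i(t_0+t)} .
\end{equation}
So $e^\beta$ runs once around a circle, and $\beta(2\pi)\in\{0,\pm2\pi i\}$. The value $0$ is excluded because $Z$ and $\gamma$ are injective. Replacing $w$ by $-w$ if necessary, we may assume that $\beta(2\pi)=2\pi i$. Extend $\beta$ by $\beta(t+2\pi)=\beta(t)+2\pi i$. Then \eqref{eq:beta} holds for all $t\ge0$, and $|\beta(t)-it|\le r-2$.

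Let $\tau$ be the vertical trajectory from $\gamma(t_0)$. Suppose that it is defined on $[0,T]$ and that $\int_0^T\omega\,\dd t\le\varepsilon$ along it. Lemma \ref{lm:frame}(2) then applies to this segment. The path $Z^{-1}\circ\beta$ on $[0,T]$ is a lift of $e^{i(t_0+t)}$ through $G$ which starts at $\gamma(t_0)$. So it equals $\gamma(t_0+t)$. Consequently
\[
R(\tau(t))\ge R_\sigma(\gamma(t_0+t))-C\qquad(0\le t\le T).
\]
By \eqref{eq:alonggamma} and Proposition \ref{prop:upper}, this implies $\int_0^T\omega\,\dd t\le\varepsilon/2$, provided $t_0$ was chosen large enough. The choice is independent of $T$. Moreover, Lemma \ref{lm:frame}(2) shows that $\tau$ is defined on $[0,T+1]$. By continuity in $T$, the trajectory $\tau$ is a vertical ray with $\int_0^\infty\omega\,\dd t\le\varepsilon$, along which $\omega$ is bounded. By Theorem \ref{thm:A}, $f$ is not complete.
\end{proof}

\section{Classification of complete constant Gaussian curvature surfaces}\label{sc:class}
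In this section we prove the classification and then apply each of the two criteria.

\subsection{The classification}\label{sbsc:C}
\begin{proof}[Proof of {\rm Theorem \ref{thm:C}}]
A complete surface is weakly complete.

(1) By Theorem \ref{thm:Wan} and the fundamental theorem of surface theory, simply connected weakly complete surfaces correspond bijectively to the pairs $(X,q)$ with $q$ nonconstant if $X=\C$. This is the classification of \cite{IK}. By Theorem \ref{thm:A}, the complete ones correspond to $\mathcal{QD}_*$.

(2) The Gauss map of a weakly complete surface is not one of the three exceptions in Theorem \ref{thm:Smith}. Indeed, the first two contradict \eqref{eq:disk} as $D$ exhausts the complement of a point, and the third has $W=\infty$, contrary to Proposition \ref{prop:RW}. So Theorem \ref{thm:Smith} gives a bijection between weakly complete surfaces and nonexceptional maps $G$, and Theorem \ref{thm:B} singles out the complete surfaces. The third exception need not be listed in the statement, because it violates \eqref{eq:crit2}. In the first two, $M$ is simply connected, because the lift of $G$ is injective.

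(3) Suppose that $(X,4\Phi)\in\mathcal{QD}_*$. By (1), the metric $g$ attached to $q=4\Phi$ is complete. It has curvature $-1$ and $(2,0)$-part $\Phi$. An isometry $(X,g)\to\mathbb H^2$ is thus a diffeomorphism with holomorphic Hopf differential $\Phi$, and hence it is harmonic.

Conversely, let $\psi:X\to\mathbb H^2$ be a surjective harmonic diffeomorphism with Hopf differential $\Phi$. We may assume that it preserves orientation. Put $q=4\Phi$ and $h=4|\psi_z|^2|\dd z|^2$, the norm being the hyperbolic one. Then $h>|q|$, and by the Bochner formula $h$ has curvature $-\frac14(1-|q|^2/h^2)$. The metric pulled back by $\psi$ is the metric $g$ of \eqref{eq:g}. It is complete, and hence so is $h\ge g$. Theorems \ref{thm:Wan} and \ref{thm:A} give $(X,q)\in\mathcal{QD}_*$.
\end{proof}

\begin{remark}
Part (3) also describes the entire minimal graphs in $\mathbb H^2\times\R$. A map $(\psi,H)$ into this space is conformal and minimal when $\psi$ and $H$ are harmonic and $\psi$ has Hopf differential $-H_z^2\,\dd z^2$. So a real harmonic function $H$ on $X$ is the height function of a conformally parametrized entire minimal graph if and only if $(X,-4H_z^2\,\dd z^2)\in\mathcal{QD}_*$. The vertical trajectories are the gradient lines of $H$.
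\end{remark}

\subsection{Prescribed Klotz differentials}
Our examples use the simply connected domains
\[
U_b=\{x+iy\mid |x|<b\log(2+|y|)\},\qquad b>1 .
\]

\begin{corollary}\label{cor:growth}
The weakly complete surface with Klotz differential $Q\,\dd z^2$ on $\D$ is complete if
\[
\limsup_{|z|\to1}\frac{(1-|z|^2)\,|KQ(z)|^{1/2}}{\log\log\frac1{1-|z|}}<\frac2\pi .
\]
The constant $2/\pi$ cannot be replaced by a larger one.
\end{corollary}
\begin{proof}
The numerator is $1/\lambda$, where $\lambda|\dd w|$ is the Poincar\'e metric of $\D$ written in a natural chart. The denominator is asymptotic to $\log d$, where $d$ is the Poincar\'e distance from the origin. Let $\lambda_\mu$ be the Poincar\'e density of $\{|x|+\mu|y|<1\}$ at $0$. As $\mu\to0$ these domains exhaust a strip of width two, so $\lambda_\mu\to\pi/2$. Fix $\mu$ such that $1/\lambda_\mu$ exceeds the limit superior. By the Schwarz lemma,
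\[
R_\mu\le\lambda_\mu/\lambda\le\log d\qquad\text{near }\partial\D .
\]
Suppose that the surface is not complete. By Theorem \ref{thm:A} and Proposition \ref{prop:lower}, there is a vertical ray with $\int e^{-R_\mu}\,\dd y<\infty$. Along it $R_\mu\to\infty$. So the ray tends to $\partial\D$ and $\lambda\to0$, whence $d\le y$ for large $y$. Then $e^{-R_\mu}\ge1/y$ for large $y$, a contradiction.

For sharpness, take $q=\dd w^2$ on $U_b\cong\D$. On the imaginary axis $R=b\log(2+y)$ for large $y$, so \eqref{eq:crit} fails. After translation by $-iy$ and scaling by $1/\log|y|$, the domains $U_b$ converge to the strip $|x|<b$ as $|y|\to\infty$. The Carath\'eodory kernel theorem and the Koebe one-quarter theorem give
\[
1/\lambda\le(2b/\pi+o(1))\log|y|,\qquad d\ge c|y|/\log|y|,
\]
uniformly in $x$. Also, $1/\lambda$ is bounded where $y$ is bounded. So the limit superior is at most $2b/\pi$, and $b>1$ is arbitrary.
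\end{proof}

\begin{corollary}\label{cor:generic}
The entire functions $P$ such that $P\,\dd z^2$ is the Hopf differential of a harmonic diffeomorphism of $\C$ onto $\mathbb H^2$ contain a dense $G_\delta$ set for the topology of locally uniform convergence.
\end{corollary}
\begin{proof}
Let $\mathcal U_m$ be the set of $P\not\equiv0$ such that, for some $r>m$, every point of the circle $|z|=r$ is joined to a zero of $P$ by a path with $\int|P|^{1/2}|\dd z|<1$. It is open by Hurwitz's theorem. It is dense, because $(1+(z/r)^N)P$ belongs to it for $r>m$ and large $N$, and converges to $P$ on $|z|<r$. Let $P\in\bigcap_m\mathcal U_m$ and $q=4P\,\dd z^2$. Then $R\le2\sqrt2$ on arbitrarily large circles. A vertical ray violating \eqref{eq:crit} would have $R\to\infty$. It would therefore diverge and cross these circles at arbitrarily late times, which is impossible. Now apply Theorem \ref{thm:C}(3).
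\end{proof}

\subsection{Prescribed hyperbolic Gauss maps}
Let $G:M\to\hat\C$ be as in Theorem \ref{thm:Smith}. We write $f_K$ for the weakly complete surface of curvature $K$ with Gauss map $G$.

\begin{corollary}\label{cor:picard}
If three points of $\hat\C$ have finite, possibly empty, preimages in $M$, then $f_K$ is complete for every $-1<K<0$.
\end{corollary}
\begin{proof}
Otherwise there is a vertical ray $\zeta\in i[0,\infty)$ on which $\omega$ is integrable. By \eqref{eq:Lax}, the matrix $\Psi e^{-\zeta\Lambda}$ has logarithmic derivative $e^{\zeta\Lambda}Ee^{-\zeta\Lambda}$. Using Lemma \ref{lm:basic}(2), we see that it converges to some $A\in\mathrm{SL}_2\C$ as $\Im\zeta\to\infty$, uniformly for bounded $\Re\zeta$. Thus $G=A\cdot e^{\zeta+o(1)}$. Every value $A\cdot e^{\zeta_0}$ is therefore taken near $\zeta_0+2\pi im$ for all large $m$. These points give infinitely many points of $M$, since $\omega$ tends to zero along them. So at most two values have finite preimages.
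\end{proof}

\begin{corollary}\label{cor:critical}
There is $K_*\in[-1,0]$ such that $f_K$ is complete for $K_*<K<0$ and incomplete for $-1<K<K_*$. For $G=\exp$ on $U_b$, the surface $f_K$ is complete if and only if $K\ge-1/b^2$.
\end{corollary}
\begin{proof}
The spirals and the function $W$ depend only on $G$, and the integrand in \eqref{eq:crit2} increases with $K$. This gives the first claim.

Let $G=\exp$ on $U_b$. Translations are exponential charts, so $W(it)\ge b\log(2+t)$ for large $t$. Hence \eqref{eq:crit2} fails on the spiral $Z\mapsto Z+it_0$ when $b\kappa>1$.

For an upper bound on $W$, let $k:\Diamond_L\to U_b$ be an exponential chart with $L$ large and $e^k=A\circ\exp$. The zero and the pole of $A$ lie outside the annulus $\{|\log|z||<L-\pi\}$. They lie on different sides of it, since otherwise $k(2\pi i)=k(0)$. As in \eqref{eq:twocharts}, we get $k'(s)=\pm1+O(e^{|s|-L})$ for real $|s|\le L-5$. So both points $k(0)\pm L$ are within a bounded distance of $U_b$. This shows that
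\[
W(Z)\le b\log(2+|\Im Z|)+C_b .
\]
On any spiral, $e^{k(it)}$ is periodic, so $\Im k(it)=O(t)$. Hence \eqref{eq:crit2} holds on every spiral when $b\kappa\le1$.
\end{proof}

\appendix
\section{The equation $\Delta v=v$}\label{ap:Bessel}
A continuous function with $\Delta v\ge v$ in the weak sense has no positive local maximum. This is the maximum principle used above. The maximum of two such functions satisfies the same inequality.

Let $\mathsf I_0$, $\BK_0$ and $\BK_2$ be the modified Bessel functions, and write $\xi+i\eta=re^{i\theta}$. The functions $\mathsf I_0(r)$ and $\BK_0(r)$ solve $\Delta v=v$, the latter for $r>0$. We have $\mathsf I_0(0)=1$ and $\mathsf I_0(r)\ge ce^{r/2}$. The functions $\BK_0$ and $\BK_2$ are positive and decreasing, and they are $O(e^{-r})$ as $r\to\infty$.

The fundamental solutions of $1-\Delta$ on the plane and on the line are $\BK_0(r)/2\pi$ and $e^{-|\xi|}/2$. Therefore
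\begin{equation}\label{eq:intK}
\int_\R\BK_0\big(\sqrt{\xi^2+\eta^2}\big)\,\dd\eta=\pi e^{-|\xi|}.
\end{equation}
Differentiation gives a further solution and its integral:
\begin{equation}\label{eq:v}
v(\xi,\eta):=(\partial_\xi^2-\partial_\eta^2)\BK_0(r)=\BK_2(r)\cos2\theta,\qquad
\int_\R v(\xi,\eta)\,\dd\eta=\pi e^{-\xi}\quad(\xi>0).
\end{equation}

\begin{thebibliography}{99}
\bibitem{AMM} I.~Ani\'c, V.~Markovi\'c and M.~Mateljevi\'c, Uniformly bounded maximal $\varphi$-disks, Bers space and harmonic maps, \emph{Proc. Amer. Math. Soc.} 128 (2000).
\bibitem{ATW} T.~K.~K.~Au, L.-F.~Tam and T.~Y.~H.~Wan, Hopf differentials and the images of harmonic maps, \emph{Comm. Anal. Geom.} 10 (2002).
\bibitem{BSS} F.~Bonsante, A.~Seppi and P.~Smillie, Completeness of convex entire surfaces in Minkowski 3-space, preprint (2023).
\bibitem{CR} P.~Collin and H.~Rosenberg, Construction of harmonic diffeomorphisms and minimal graphs, \emph{Ann. of Math.} 172 (2010).
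\bibitem{DW} D.~Dumas and M.~Wolf, Polynomial cubic differentials and convex polygons in the projective plane, \emph{Geom. Funct. Anal.} 25 (2015).
\bibitem{HTTW} Z.-C.~Han, L.-F.~Tam, A.~Treibergs and T.~Wan, Harmonic maps from the complex plane into surfaces with nonpositive curvature, \emph{Comm. Anal. Geom.} 3 (1995).
\bibitem{IK} J.~Inoguchi and S.-P.~Kobayashi, A classification of constant Gaussian curvature surfaces in the three-dimensional hyperbolic space, arXiv:2404.08235.
\bibitem{La} F.~Labourie, Un lemme de Morse pour les surfaces convexes, \emph{Invent. Math.} 141 (2000).
\bibitem{Li} Q.~Li, On the uniqueness of vortex equations and its geometric applications, \emph{J. Geom. Anal.} 29 (2019).
\bibitem{Minsky} Y.~Minsky, Harmonic maps, length, and energy in Teichm\"uller space, \emph{J. Differential Geom.} 35 (1992).
\bibitem{Nomizu} K.~Nomizu, Isometric immersions of the hyperbolic plane into the hyperbolic space, \emph{Math. Ann.} 205 (1973).
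\bibitem{RS} H.~Rosenberg and J.~Spruck, On the existence of convex hypersurfaces of constant Gauss curvature in hyperbolic space, \emph{J. Differential Geom.} 40 (1994).
\bibitem{Smith} G.~Smith, M\"obius structures, hyperbolic ends and $k$-surfaces in hyperbolic space, in \emph{In the Tradition of Thurston II}, Springer, 2022.
\bibitem{Spivak} M.~Spivak, \emph{A Comprehensive Introduction to Differential Geometry}, Vol.~IV, Publish or Perish, 1979.
\bibitem{Strebel} K.~Strebel, \emph{Quadratic Differentials}, Springer, 1984.
\bibitem{Wan} T.~Y.~H.~Wan, Constant mean curvature surface, harmonic maps, and universal Teichm\"uller space, \emph{J. Differential Geom.} 35 (1992).
\bibitem{WanAu} T.~Y.~H.~Wan and T.~K.~K.~Au, Parabolic constant mean curvature spacelike surfaces, \emph{Proc. Amer. Math. Soc.} 120 (1994).
\end{thebibliography}
\end{document}
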